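# The extreme orders of the discrepancy of $\alpha n^2$ for badly approximable $\alpha$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the smallest and the largest order of the discrepancy of $\alpha n^2$ modulo one, $n\le N$, among the numbers $\alpha$ with bounded partial quotients. The smallest order of the counting error is $\sqrt N$, and it is attained on a set of Hausdorff dimension one. The largest is $\sqrt N\exp\{c(\log N)^{1/4}/\log\log N\}$, up to the value of $c$. It is attained already by the sum of the fractional parts of $\alpha n^2$.

MSC2020 subject classification: Primary 11K38; secondary 11J71, 11L15, 11F27.

## 1 Introduction

Let $\alpha$ be irrational and write $e(x)=e^{2\pi ix}$. The distribution of $\alpha n^2$ modulo one is measured by

$$\Delta_N(\alpha)=\sup_{I}\big|\#\{n\le N:\{\alpha n^2\}\in I\}-N|I|\big|,$$

where $I$ runs over the subintervals of $[0,1)$. Two related sums are

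$$R_N(\alpha)=\sum_{n\le N}\Big(\{\alpha n^2\}-\frac12\Big),\qquad S_N(\alpha)=\sum_{n\le N}e(\alpha n^2).$$

Integration by parts, in the form of Koksma's inequality, shows that both are $O(\Delta_N(\alpha))$.

The study of these quantities goes back to Hardy and Littlewood (1914), Weyl (1916) and Behnke (1924). Hardy and Littlewood proved that $S_N(\alpha)=O(\sqrt N)$ if $\alpha$ is badly approximable, that is, has bounded partial quotients. They also proved that $S_N(\alpha)=o(\sqrt N)$ holds for no irrational $\alpha$, so the same is true of $\Delta_N(\alpha)$. For badly approximable $\alpha$, Weyl's method gives $\Delta_N(\alpha)=O(N^{1/2+\varepsilon})$. The factor $N^\varepsilon$ comes from the divisor function and can be taken to be $\exp(C\log N/\log\log N)$. We know of no better bound in the literature.

More is known for almost every $\alpha$. Baker (1981) gives $\Delta_N=O(\sqrt N(\log N)^{3/2+\varepsilon})$, and Fiedler, Jurkat and Körner (1977) show that $S_N\neq O(\sqrt N(\log N)^{1/4})$. See Aistleitner and Larcher (2016) for other polynomials. These results say nothing about badly approximable numbers, which form a null set.

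For the linear sequence $\alpha n$, the badly approximable numbers all have the optimal counting error $O(\log N)$. The quadratic case raises two questions. *Is there an $\alpha$ with the optimal order $\Delta_N(\alpha)=O(\sqrt N)$? How much of the factor $N^\varepsilon$ is needed when $\alpha$ is badly approximable?*

We answer both. Such $\alpha$ exist, and they form a set of full Hausdorff dimension. On the other hand, the factor needed in general is $\exp(c\mathcal L(N))$, up to the value of $c$, where

$$\mathcal L(N)=\frac{(\log N)^{1/4}}{\log\log N}.$$

The closest earlier results concern lattice points under the parabola $y=x^2/q$, with $q$ an integer. Improving on Popov (1975), Chamizo and Pastor (2016) and Huang and Li (2019) found an error term of maximal order $\sqrt q\exp(c\sqrt{\log q}/\log\log q)$, caused by highly composite $q$. Such denominators also drive our lower bound. For a fixed irrational, however, we must produce them among the convergents and control all competing rational approximations.

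Three further ideas are borrowed. We use expansion modulo $m$ for continued fractions with bounded partial quotients, as Bourgain and Kontorovich (2014) do. We treat quadratic sums as automorphic functions, as in Marklof (1999). We select $\alpha$ by a variant of the method of Peres and Schlag (2010); see also Badziahin and Velani (2011).

Section 2 bounds averages of the sums $S_N(h\alpha)$ by a divisor sum. Section 3 states the main results, and Section 4 contains the remaining proofs. The appendix proves the selection lemma.

### 1.1 Notation

We write $\|x\|$ for the distance from $x$ to $\mathbb Z$, and $h\sim H$ for $H\le h<2H$. The letter $p$ denotes a prime and $\tau$ the divisor function. The set $\mathrm{Bad}(B)$ consists of all $\alpha$ with $v\|v\alpha\|\ge1/B$ for every integer $v\ge1$. For such $\alpha$, consecutive convergent denominators have ratio at most $B$, and $h\alpha\in\mathrm{Bad}(hB)$.

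We put

$$\sigma(v)=\sum_{d\mid v}d^{-3/4},\qquad G(b,k)=\sum_{n \bmod k}e(bn^2/k).$$

We have $|G(b,k)|\le\sqrt{2k\gcd(b,k)}$ and $\log\sigma(v)=\sum_{p\mid v}p^{-3/4}+O(1)$. The prime number theorem gives

$$\max_{v\le X}\log\sigma(v)=(4+o(1))\mathcal L(X).\tag{1}$$

## 2 A general estimate

Let $N\ge2$ be real. Call a reduced fraction $r=b/k$ *admissible* for $\theta$ if $1\le k\le8N$ and $|k\theta-b|\le1/(8N)$. One exists by Dirichlet's theorem. If $r$ is admissible for $h\alpha$, then $r/h$ approximates $\alpha$. The following theorem shows that the divisors of its denominator govern the size of $S_N(h\alpha)$ on average.

**Theorem 1.** *Let $\alpha\in\mathrm{Bad}(B)$ and $N,K\ge2$, and let $\mathcal H$ be a nonempty set of integers in $[1,K]$. For $h\in\mathcal H$, let $r_h$ be admissible for $h\alpha$, and let $v_h$ be the denominator of $r_h/h$ in lowest terms. Then*

$$\sum_{h\in\mathcal H}\frac{|S_N(h\alpha)|}{h}\ll_B\sqrt N(\log NK)^5\max_{h\in\mathcal H}\sigma(v_h).$$

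*Proof.* See Section 2.1. ∎

### 2.1 Proof of Theorem 1

For any reduced fraction $r=b/k$, set

$$V_N(\theta,r)=\frac{G(b,k)}k\int_0^Ne((\theta-r)x^2)\,dx,\qquad \lambda(\theta,r)=\max\Big(\frac kN,\ N|k\theta-b|\Big).$$

The integral is $O(\min(N,|\theta-r|^{-1/2}))$, so

$$V_N(\theta,r)\ll\sqrt{N/\lambda(\theta,r)}.\tag{2}$$

We need the following classical approximation.

**Lemma 2.** *If $r$ is admissible for $\theta$, then $S_N(\theta)=V_N(\theta,r)+O(\sqrt N\log N)$.*

*Proof.* Put $\beta=\theta-r$, so that $|2\beta x|\le1/(4k)$ on $[0,N]$. Expand $e(bn^2/k)=\sum_{-k/2<j\le k/2}c_je(jn/k)$. Here $c_0=G(b,k)/k$ and $|c_j|\le\sqrt{2/k}$. For $j\ne0$, the Kusmin–Landau inequality gives $\sum_{n\le N}e(\beta n^2+jn/k)\ll k/|j|$. For $j=0$, van der Corput's lemma replaces the sum by the integral with error $O(1)$. ∎

Write $\lambda_h=\lambda(h\alpha,r_h)\in[1/N,8]$, $L=\log NK$ and $\Sigma=\max_{\mathcal H}\sigma(v_h)$. By Lemma 2 and (2), it suffices to prove

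$$\sum_{h\in\mathcal H}h^{-1}\lambda_h^{-1/2}\ll_BL^5\Sigma.\tag{3}$$

For $r_h=b/k$, put $d=\gcd(h,b)$ and $g=h/d$. The vector $(v,c)=(gk,b/d)$ is primitive, and $v=v_h$. Restrict attention to $g\sim U$ and $\lambda/2<\lambda_h\le\lambda$, where $U$ and $\lambda$ are powers of two. There are $O(L^2)$ such ranges, and the sum of $1/d$ is $O(L)$. Hence (3) follows if, in each range, the number of values taken by $g$ is

$$O_B(U\lambda^{1/2}L^2\Sigma).\tag{4}$$

This is trivial for $\lambda\ge1$, so let $\lambda<1$ and put $X=U\lambda^2$. The vector $(v,c)$ lies in the parallelogram

$$|v|\le2U\lambda N,\qquad|v\alpha-c|\le\lambda/N,$$

which has area $8X$. Since $\alpha\in\mathrm{Bad}(B)$, the range is empty unless $X\ge1/(2B)$.

Multiply the prime factors of $g$ together one at a time, stopping if the product exceeds $\lambda^{-2}$. This gives $g=g_1g_2g_3$, where

$$g_1\le\max(1,2X),\qquad g_2\le\lambda^{-2},\qquad g_3\text{ is }1\text{ or a prime}.$$

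Fix $g_1$. The condition $g_1\mid v$ defines a lattice of determinant $g_1$. If the parallelogram contains two independent points of this lattice, it contains $O(X/g_1)$ of its points. Otherwise it contains at most one primitive vector of the lattice with $v>0$. In either case there are $O_B(X/g_1)$ choices of $(v,c)$.

Given $v=v_h\le 8NK$, there are at most $\lambda^{-3/2}\Sigma$ choices of its divisor $g_2$, and $O(L)$ choices of $g_3$. Summing over $g_1$ gives $O_B(X\lambda^{-3/2}L^2\Sigma)$, which is (4). ∎

## 3 The discrepancy of quadratic sequences

### 3.1 The largest order

**Theorem 3.** *If $\alpha$ is badly approximable, then*

$$\Delta_N(\alpha)\le\sqrt N\exp\{(4+o(1))\mathcal L(N)\}.$$

*Proof.* The Erdős–Turán inequality gives $\Delta_N\ll1+\sum_{h\le N}|S_N(h\alpha)|/h$. Fix $\eta>0$. For $h\le N^\eta$, apply Theorem 1 and (1), noting that $v_h\le8N^{1+\eta}$. For larger $h$, apply Lemma 9 below. Then let $\eta\to0$. ∎

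The function $\mathcal L$ cannot be replaced by one of smaller order, even in a bound for $R_N$.

**Theorem 4.** *There are $c>0$ and a number $\alpha$ with all partial quotients in $\{1,2\}$ such that, for infinitely many $N$,*

$$|R_N(\alpha)|\ge\sqrt N\exp\{c\mathcal L(N)\}.\tag{5}$$

*Proof.* See Section 4.1. ∎

### 3.2 The smallest order

**Theorem 5.** *The set of badly approximable $\alpha$ with $\Delta_N(\alpha)=O(\sqrt N)$ has Hausdorff dimension one.*

*Proof.* See Section 4.2. ∎

### Discussion of the results

- The badly approximable numbers include some that are better than almost every number, and others that are worse by more than any power of $\log N$.
- The exponent $3/4$ in $\sigma$ arises as follows. If $h$ divides a convergent denominator $q$, then $S_N(h\alpha)$ can have size $h^{1/4}\sqrt N$ at $N=q/\sqrt h$. This frequency has weight $1/h$ in the Fourier series of $\{x\}$.
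- Theorem 5 requires cancellation between different frequencies. Even the bound $S_N(h\alpha)\ll\sqrt N$ for all $h$ would leave a factor $\log N$ in the Erdős–Turán inequality.
- We do not determine the best constant in the exponent, which lies between $c$ and $4$. Nor do we determine the order for an individual number such as $\sqrt2$.

### 3.3 Some applications

**Lattice points under a parabola.** We have

$$\sum_{n\le N}\lfloor\alpha n^2\rfloor=\frac{\alpha N(N+1)(2N+1)}6-\frac N2-R_N(\alpha).$$

Theorems 3 and 4 give the maximal order of the error for badly approximable $\alpha$, up to the constant in the exponent.

**Functions of bounded variation.** Let $f$ have bounded Hardy–Krause variation $V_{\rm HK}(f)$ on $[0,1]^2$. The Koksma–Hlawka inequality gives

$$\Big|\sum_{n\le N}f\Big(\frac nN,\{\alpha n^2\}\Big)-N\int f\Big|\le V_{\rm HK}(f)\Big(1+\max_{M\le N}\Delta_M(\alpha)\Big).$$

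For the numbers in Theorem 5, the error is therefore $O(\sqrt N)$ uniformly over $V_{\rm HK}(f)\le1$.

## 4 Proofs of Theorems 4 and 5

### 4.1 Proof of Theorem 4

Fix a word of even length in $\{1,2\}$. We prolong it to another word of even length with the following property. Every $\alpha=[0;a_1,a_2,\dots]$ that begins with the longer word and continues in $\{1,2\}$ satisfies (5) at some $N$ beyond a prescribed bound. Iterating this step proves the theorem. All such $\alpha$ lie in $\mathrm{Bad}(4)$.

Let $Z$ be a large integer, and put

$$P=\operatorname{lcm}(1,\dots,Z),\qquad K=e^{Z/16},\qquad\Lambda=Z^{1/4}/\log Z.$$

Then $\log P=(1+o(1))Z$ and $\log\sigma(P)=(4+o(1))\Lambda$. Proposition 6 supplies a prolongation whose last convergent $a/q$ and preceding convergent $a'/q'$ have three properties:

1. $q\equiv0$ and $a\equiv1\pmod{4P}$, and $\log q\ll Z$ with an absolute constant.
2. $\sum_{p\mid q,\ p>Z}p^{-3/4}=o(1)$.
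3. $\log\sigma(xq+yq')\le(3+o(1))\Lambda$ for all coprime $x,y$ with $|x|\le9K$, $0<|y|\le9K$ and $xq+yq'>0$.

As the length is even, $qa'-aq'=1$, and $\beta=\alpha-a/q$ satisfies $1/4\le q^2\beta\le1$.

Let $q/K\le N\le q$. Since $\|\alpha n^2\|\gg n^{-2}$, the truncated Fourier series of $\{x\}$ gives

$$R_N(\alpha)=-\frac1\pi\operatorname{Im}\sum_{h\le N^3}\frac{S_N(h\alpha)}h+O(1).$$

By property 1, $N^\eta\le K\le N$ for an absolute $\eta>0$. Lemma 9 then bounds the terms with $h>K$ by $\sqrt NZ^{O(1)}$.

For $h\le K$, let $r_h=ha/q$ if this fraction, in lowest terms, is admissible for $h\alpha$. Otherwise choose any admissible $r_h$ and place $h$ in $\mathcal H$. For $h\in\mathcal H$, (2) gives $V_N(h\alpha,ha/q)\ll\sqrt N$.

For $h\in\mathcal H$, write $r_h/h=c/v$ in lowest terms. Then $c/v\ne a/q$, $v\le8Kq$ and $|v\alpha-c|\le K/q$. We have $v=xq+yq'$ with the coprime integers $x=va'-cq'$ and $y=qc-av\ne0$. Both $|q\alpha-a|$ and $|q'\alpha-a'|$ are at most $1/q$, so $|x|,|y|\le9K$. Property 3, Theorem 1 and Lemma 2 now yield

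$$R_N(\alpha)=-\frac1\pi\operatorname{Im}\sum_{h\le K}\frac{G(ha,q)}{hq}\int_0^Ne(h\beta x^2)\,dx+O\big(\sqrt Ne^{(3+o(1))\Lambda}\big).\tag{6}$$

We integrate this against $N^{-3/2}$. For $\gamma>0$, integration by parts gives

$$\int_0^\infty N^{-3/2}\int_0^Ne(\gamma x^2)\,dx\,dN=\kappa\gamma^{-1/4},\qquad\kappa=\Gamma(1/4)(2\pi)^{-1/4}e^{i\pi/8}.$$

Restricting $N$ to $[q/K,q]$ changes this by $O(\sqrt{q/K}+(\gamma q)^{-1/2})$. Since $|G(ha,q)|\le\sqrt{2hq}$, these changes contribute $O(\log K)$ in total. Hence

$$\int_{q/K}^q\frac{R_N(\alpha)}{N^{3/2}}\,dN=-\frac{\operatorname{Im}(\kappa\mathfrak S)}{\pi(q^2\beta)^{1/4}}+O\big(e^{(3+o(1))\Lambda}\big),\qquad\mathfrak S=\sum_{h\le K}\frac{G(ha,q)}{h^{5/4}\sqrt q}.\tag{7}$$

It remains to evaluate $\mathfrak S$. If $h\mid P$, then $4\mid q/h$ and $a\equiv1\pmod{4h}$. Gauss's formula gives

$$G(ha,q)=hG(a,q/h)=(1+i)\sqrt{hq}\,\Big(\frac{q/h}a\Big)=(1+i)\sqrt{hq}\,\Big(\frac qa\Big),$$

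where the last factor is a Jacobi symbol independent of $h$. Moreover,

$$\sum_{h\mid P,\ h>K}h^{-3/4}\le K^{-1/8}\sum_{h\mid P}h^{-5/8}=o(1).$$

Thus the divisors of $P$ contribute $\pm(1+i)\sigma(P)+o(1)$ to $\mathfrak S$.

The other terms have total modulus at most $\sqrt2(E-\sigma(P))$, where $E=\sum_{h\ge1}h^{-5/4}\gcd(h,q)^{1/2}$. We compare the Euler products of $E$ and $\sigma(P)$.

- For $p\le Z$, the factor of $E$ is at most $(1-p^{-3/4})^{-1}$. Its ratio to the factor of $\sigma(P)$ is therefore $1+O(\min(Z^{-3/4},p^{-3/2}))$.
- For $p>Z$, the factor of $E$ is $1+O(p^{-3/4})$ if $p\mid q$, and $1+O(p^{-5/4})$ otherwise.

By property 2, $E=(1+o(1))\sigma(P)$. Hence $\mathfrak S=(\pm(1+i)+o(1))\sigma(P)$.

The number $\kappa(1+i)$ has argument $3\pi/8$, so the integral in (7) has modulus $\gg\sigma(P)=e^{(4+o(1))\Lambda}$. Some $N\in[q/K,q]$ therefore satisfies $|R_N(\alpha)|\gg\sqrt N\sigma(P)/Z$. As $\log N\asymp Z$, this gives (5) at $\lfloor N\rfloor$ with an absolute $c>0$. ∎

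**Proposition 6.** *For all large $Z$, the given word has a prolongation of even length with properties 1–3.*

*Proof.* Put $A_j=\begin{pmatrix}j&1\\1&0\end{pmatrix}$. The product of these matrices along a word is $M=\begin{pmatrix}q&q'\\a&a'\end{pmatrix}$. Let $\mathcal A=\{A_iA_j:i,j\in\{1,2\}\}$. The quotients $g^{-1}g'$ of elements of $\mathcal A$ include

$$u=\begin{pmatrix}1&0\\1&1\end{pmatrix},\qquad w=\begin{pmatrix}2&1\\-1&0\end{pmatrix},\qquad\text{and}\quad uwu^{-1}=\begin{pmatrix}1&1\\0&1\end{pmatrix}$$

lies in the group they generate. That group is therefore $SL_2(\mathbb Z)$.

We use the following consequence of Selberg's (1965) theorem; see Lubotzky (1994, Chapter 4). For every finite generating set of $SL_2(\mathbb Z)$ there is $\delta>0$ such that, for every $m$ and every mean-zero function $f$ on $SL_2(\mathbb Z/m\mathbb Z)$, some generator $g$ has $\|f-gf\|_2\ge\delta\|f\|_2$. The identity

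$$\Big\|\frac14\sum_{g\in\mathcal A}gf\Big\|_2^2=\|f\|_2^2-\frac1{32}\sum_{g,g'\in\mathcal A}\|f-g^{-1}g'f\|_2^2$$

shows that averaging over $\mathcal A$ has norm at most an absolute $\rho<1$ on such functions.

Append $2\lceil CZ\rceil$ independent uniform digits to the word, with $C$ a large absolute constant. Then $\log q\ll Z$. For every $m\le e^{4Z}$, the matrix $M$ takes each value in $SL_2(\mathbb Z/m\mathbb Z)$ with between $1/2$ and $3/2$ times the uniform probability. Condition on

$$M\equiv\begin{pmatrix}0&-1\\1&0\end{pmatrix}\pmod{4P},$$

which gives property 1. Let $x,y$ be coprime, and let $d\le e^{2Z}$ be squarefree and prime to $P$. By the Chinese remainder theorem, the conditional probability satisfies

$$\mathbb P(d\mid xq+yq')\le3\prod_{p\mid d}\frac1{p+1}\le\frac3d.\tag{8}$$

The integers in properties 2 and 3 have $O(Z)$ prime factors. Those exceeding $Z^2$ therefore contribute $O(Z^{-1/2})$ to $\sum p^{-3/4}$. By (8), the contribution of the prime factors of $q$ in $(Z,Z^2]$ has expectation $O(Z^{-3/4})$. So property 2 holds with probability $1-o(1)$.

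Put $k=\lfloor Z/\log Z\rfloor$. By (8), the probability that $xq+yq'$ has at least $k$ distinct prime factors in $(Z,Z^2]$ is at most

$$\frac3{k!}\Big(\sum_{Z<p\le Z^2}\frac1p\Big)^k=e^{-(1+o(1))Z}.$$

There are $O(e^{Z/8})$ pairs $(x,y)$. With probability $1-o(1)$, these primes therefore contribute at most $kZ^{-3/4}\le\Lambda$ for every pair.

Finally, a prime $p\le Z$ dividing $xq+yq'$ divides $y$. By (1), such primes contribute at most $(4+o(1))\mathcal L(9K)=(2+o(1))\Lambda$. This gives property 3. ∎

### 4.2 Proof of Theorem 5

We begin with three standard estimates. First, Abel summation and the $L^1$ bound for the Dirichlet kernel give

$$\sup_t\Big|\sum_{h\sim H}c_hb_he(ht)\Big|\ll C\log(2H)\,\sup_t\Big|\sum_{h\sim H}b_he(ht)\Big|\tag{9}$$

whenever the supremum and the total variation of $(c_h)$ are at most $C$.

Second, Vaaler (1985, Theorems 6 and 18) approximates $\{x\}-1/2$ by a trigonometric polynomial with coefficients $-\phi(|h|/K)/(2\pi ih)$, $0<|h|<K$, where $\phi$ decreases from $1$ to $0$. The error is at most $(2K)^{-1}\sum_{|h|<K}(1-|h|/K)e(hx)$. Take for $K$ the largest power of two not exceeding $\sqrt N$. With (9), we obtain

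$$\max_{M\le N}\Delta_M(\alpha)\ll\sqrt N+\sum_{H\le\sqrt N}\frac{\log2H}H\,T_{N,H}(\alpha),\tag{10}$$

where

$$T_{N,H}(\alpha)=\max_{M\le N}\sup_t\Big|\sum_{h\sim H}S_M(h\alpha)e(ht)\Big|.$$

Here and in the rest of this subsection, $N$ and $H$ are powers of two.

Third, Fiedler, Jurkat and Körner (1977) prove that $\sum_{n\le X}e(\theta n^2+\beta n)\ll Xk^{-1/2}+k^{1/2}$, uniformly in $\beta$, for every convergent denominator $k$ of $2\theta$. If $\theta\in\mathrm{Bad}(B)$, we may choose $k$ within a factor $\sqrt{2B}$ of $X$, and then

$$\sum_{n\le X}e(\theta n^2+\beta n)\ll B^{1/4}X^{1/2}.\tag{11}$$

For $z=x+iy$ in the upper half-plane $\mathbb H$, put

$$\vartheta(z)=\sum_{n\in\mathbb Z}e(n^2z),\qquad\Theta_h(z)=(hy)^{1/4}\vartheta(hz),\qquad\operatorname{ht}(z)=\max_{(c,d)\in\mathbb Z^2\setminus0}\frac y{|cz+d|^2}.$$

The transformation law of $\vartheta$ gives

$$|\Theta_h(z)|^4\ll\operatorname{ht}(hz)\le h\operatorname{ht}(z).\tag{12}$$

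Define

$$F_H(z)=\frac1H\sup_t\Big|\sum_{h\sim H}\Theta_h(z)e(ht)\Big|,\qquad F_H^*=F_H\,\mathbf 1\{\operatorname{ht}\le H^{11}\}.$$

For $2\le H\le\sqrt N$, set $y_0=1/(HN^2)$ and

$$\omega(\xi)=\min\Big(\frac1{|\xi|+y_0},\frac{H^2y_0}{(|\xi|+y_0)^2}\Big),\qquad W_{N,H}(\alpha)=\frac1{y_0}\int_{y_0}^{2y_0}\!\!\int_{\mathbb R}F_H^*(\alpha+\xi+iy)\,\omega(\xi)\,d\xi\,dy.$$

Note that $\int\omega\ll\log H$, and that $W_{N,H}$ varies by a factor of at most $4$ on an interval of length $y_0$. Proposition 7 shows that $W_{N,H}$ controls $T_{N,H}$. Proposition 8 shows that it is small on average over short intervals.

We now apply Lemma 11 of the appendix, whose terminology we use. Fix $\mu$ with $2^{-1/1600}<\mu<1$. We forbid two kinds of dyadic intervals.

*First kind.* Let $B=2^b$. For each fraction $c/v$ with $2^j\le v<2^{j+1}$, forbid the intervals of level $n=2j+b$ within distance $2^{-n}$ of $c/v$. Give them depth $b$. Distinct fractions in this range are $4^{-j-1}$ apart, so these intervals fill a proportion $O(2^{-b})$ of any interval of level $2j$. Choose $b$ so large that their contribution to $\sum_r\varepsilon_r\mu^{-r}$ is at most $(1-\mu)/4$.

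Every surviving point then lies in $\mathrm{Bad}(B)$. Moreover, if $J$ is alive of level $m$ and $x\in J$, then

$$\operatorname{ht}(x+i|J|)\le B.\tag{13}$$

Indeed, for $z=x+i|J|$ and $2^j\le v<2^{j+1}$, the quantity $|J|/|vz-c|^2$ is at most $1/(2v\|vx\|)\le B$ if $2j+b\le m$. Otherwise it is at most $1/(v^2|J|)\le B$.

*Second kind.* For $H_0\le H\le\sqrt N$, let $2^{-n}=y_0$. Forbid the intervals of level $n$ on which $W_{N,H}$ exceeds $H^{-1/16}$ somewhere. Give them depth $r=\min(n,100\log_2H)$. By (13), Proposition 8 and Markov's inequality, they fill a proportion $O_B(H^{-1/16})$ of each alive interval of level $n-r$.

For given $n$ and $r$, the value of $H$ determines $N$, and $H\ge2^{r/100}$. The total proportion is thus $O_B(2^{-r/1600})$, and it is zero for $r<\log_2H_0$. For large $H_0$, the contribution to $\sum_r\varepsilon_r\mu^{-r}$ is again at most $(1-\mu)/4$.

By Lemma 11, the surviving set has dimension at least $\log_2(2\mu)$. Let $\alpha$ belong to it. In (10), use (11) for $H<H_0$ and Proposition 7 for $H\ge H_0$. This gives

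$$\max_{M\le N}\Delta_M(\alpha)\ll_B\sqrt N\Big(1+\sum_{H<H_0}H^{1/4}\log2H+\sum_{H\ge H_0}H^{-1/16}\log^2H\Big)=O(\sqrt N).$$

Letting $\mu\to1$ completes the proof. ∎

**Proposition 7.** *If $\alpha\in\mathrm{Bad}(B)$ and $2\le H\le\sqrt N$, then*

$$T_{N,H}(\alpha)\ll_BH\sqrt N\,(\log H)\,\big(W_{N,H}(\alpha)+H^{-1/4}\big).$$

*Proof.* Fix $M\le N$ and put $D=N^2/H^2$. Let $\varphi$ equal $1$ on $[0,M^2]$, vanish beyond $M^2+D$, and be linear in between. The transition involves at most $N/H$ positive integers $n$. Partial summation and (11) give, for $h\sim H$,

$$2S_M(h\alpha)=\sum_{n\in\mathbb Z}\varphi(n^2)e(h\alpha n^2)+O_B(\sqrt NH^{-1/4}).$$

Let $w=\xi+iy$ with $y_0\le y\le2y_0$. Fourier inversion gives $\max(s,0)=\int_{\mathbb R}e(-sw)(2\pi iw)^{-2}d\xi$. The last sum therefore equals $\int_{\mathbb R}\vartheta(h(\alpha+w))k_h(w)\,d\xi$, where

$$k_h(w)=\frac{e(-h(M^2+D)w)-e(-hM^2w)}{hD(2\pi iw)^2}=\frac{-1}{2\pi iwD}\int_{M^2}^{M^2+D}e(-hsw)\,ds.$$

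Now $e(-hsw)=e(-hs\xi)e^{2\pi hsy}$. The first factor is absorbed by the supremum over $t$. The second is monotone in $h$ and bounded, since $hsy\le8$. Also $(hy)^{-1/4}\le\sqrt N$. Applying (9) to both expressions for $k_h$, we get

$$\sup_t\Big|\sum_{h\sim H}\vartheta(h(\alpha+w))k_h(w)e(ht)\Big|\ll H\sqrt N\,(\log H)\,F_H(\alpha+w)\,\omega(\xi).$$

It remains to replace $F_H$ by $F_H^*$. We have $\operatorname{ht}(\alpha+iy)\le B$, and hence $\operatorname{ht}(\alpha+w)\le Bu^2$ with $u=1+|\xi|/y_0$. The two functions differ only when $u\gg_BH^{11/2}$. By (12), that range contributes

$$\ll_B\int_{u\gg_BH^{11/2}}H^{1/4}u^{1/2}\cdot H^2u^{-2}\,du\ll_BH^{-1/2}$$

to $\int F_H\,\omega$. Averaging over $y$ finishes the proof. ∎

**Proposition 8.** *Let $2\le H\le\sqrt N$. Let $J$ be an interval of length $\min(1,H^{100}y_0)$ containing a point $x_0$ with $\operatorname{ht}(x_0+i|J|)\le B$. Then*

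$$\frac1{|J|}\int_JW_{N,H}(\alpha)\,d\alpha\ll_BH^{-1/8}.$$

*Proof.* Let $\Omega=3J\times[y_0,2y_0]$, where $3J$ is the concentric interval of triple length. We claim that the Euclidean mean of $(F_H^*)^4$ over $\Omega$ is $O_{B,\varepsilon}(H^{-1+\varepsilon})$.

This suffices, by Hölder's inequality and $\int\omega\ll\log H$. If $|J|=1$, periodicity takes care of all $\xi$. If $|J|<1$, the range $|\xi|>|J|$ contributes $O(H^{-95})$, because $F_H^*\ll H^3$.

The Cauchy–Schwarz inequality, applied to the square of the polynomial defining $F_H$, gives

$$F_H^4\le\frac2{H^3}\sum_{\substack{h_1+h_2=h_3+h_4\\h_i\sim H}}\Theta_{h_1}\Theta_{h_2}\overline{\Theta_{h_3}\Theta_{h_4}}.\tag{14}$$

*Case $|J|=1$.* Here $N\le H^{50}$. Integrating (14) over a period in $x$ selects the solutions of

$$h_1+h_2=h_3+h_4,\qquad h_1n_1^2+h_2n_2^2=h_3n_3^2+h_4n_4^2,\qquad h_i\sim H.\tag{15}$$

Each has weight $O(H^{-3}N^{-2}\exp(-2\pi\sum n_i^2/N^2))$. Lemma 10 with $X=N,2N,4N,\dots$ bounds the total by $O(H^{-1}N^\varepsilon)$, which proves the claim.

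*Case $|J|=H^{100}y_0<1$.* Let $\Pi$ be one of the products in (14), multiplied by $\mathbf 1\{\operatorname{ht}\le H^{11}\}$. Then $|\Pi|\ll H^{12}$. Put $Q=4h_1h_2h_3h_4$.

For $\gamma\in\Gamma_0(4h)$ with lower right entry $d$, the transformation law of $\vartheta$ (Shimura 1973) gives

$$\Theta_h(\gamma z)=\Big(\frac hd\Big)\nu(\gamma,z)\Theta_h(z),$$

where $|\nu|=1$ and $\nu$ does not depend on $h$. Hence

$$\Pi(\gamma z)=\Big(\frac{h_1h_2h_3h_4}d\Big)\Pi(z),\qquad\gamma\in\Gamma_0(Q).$$

So $\Pi$ is a function on $Y=\Gamma_1(Q)\backslash\mathbb H$, a surface of area $O(H^8)$. Its mean $\bar\Pi$ on $Y$ vanishes unless the character is principal, that is, unless $h_1h_2h_3h_4$ is a square. By the divisor bound, this happens for $O(H^{2+\varepsilon})$ quadruples.

For those quadruples, $\bar\Pi\ll\log H$. To see this, use Hölder's inequality and (12) to reduce to the mean of $\operatorname{ht}(hz)\mathbf 1\{\operatorname{ht}(hz)\le2H^{12}\}$ for $h=h_i$. The map $z\mapsto hz$ conjugates $\Gamma_1(Q)$ onto a subgroup of finite index in $SL_2(\mathbb Z)$. The mean therefore equals that of $\operatorname{ht}\cdot\mathbf 1\{\operatorname{ht}\le2H^{12}\}$ on the modular surface, which is $O(\log H)$.

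Let $\mathcal M_R$ be the operator of averaging over hyperbolic discs of radius $R$. By Selberg (1965), the spectrum of the Laplacian on mean-zero functions in $L^2(Y)$ lies in $[3/16,\infty)$. The corresponding spherical functions are $O(e^{-r/4})$ at distance $r$. Thus

$$\|\mathcal M_R\Pi-\bar\Pi\|_{L^2(Y)}\ll e^{-R/4}\|\Pi\|_{L^2(Y)}\ll e^{-R/4}H^{16}.$$

The unit disc about $z_0=x_0+i|J|$ maps to $Y$ with multiplicity $O_B(1)$, because $\operatorname{ht}(z_0)\le B$. The Cauchy–Schwarz inequality gives

$$\mathcal M_1\mathcal M_R\Pi(z_0)=\bar\Pi+O_B(e^{-R/4}H^{16}).$$

Take $R=100\log H+O(1)$ such that $\Omega$ lies in the disc of radius $R-1$ about $z_0$. The hyperbolic area of $\Omega$ is $\asymp|J|/y_0\asymp e^R$. By positivity, the mean of $(F_H^*)^4$ over $\Omega$ is

$$\ll\mathcal M_1\mathcal M_R\big[(F_H^*)^4\big](z_0)\ll_{B,\varepsilon} H^{-1+\varepsilon}+H^{-9},$$

where the last step sums the estimates above over (14). ∎

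### 4.3 Technical results

**Lemma 9.** *Let $\alpha\in\mathrm{Bad}(B)$ and $\eta>0$. There is $C=C(\eta)$ such that*

$$\sum_{N^\eta<h\le N^3}\frac{|S_N(h\alpha)|}h\ll_{B,\eta}\sqrt N(\log N)^C.$$

*Proof.* Let $N^\eta\le H\le N^3$. Weyl differencing gives

$$\sum_{h\sim H}|S_N(h\alpha)|^2\ll HN+\sum_{v\le4HN}\tau(v)\min(N,\|v\alpha\|^{-1}).$$

For each integer $j\ge2$, Landreau (1989) proves that $\tau(v)\ll_j\sum_{d\mid v,\ d\le v^{1/j}}\tau(d)^j$. Choose $j=j(\eta)$ so that only $d\le\sqrt H$ occur. The number $d\alpha$ has a convergent denominator $k\in[N,BdN]$. The usual division into blocks of length $k$ gives

$$\sum_{m\le4HN/d}\min(N,\|md\alpha\|^{-1})\ll\Big(\frac{HN}{dk}+1\Big)(N+k\log k)\ll_B\frac{HN\log N}d.$$

The sum of $\tau(d)^j/d$ is bounded by a power of $\log N$. Now apply the Cauchy–Schwarz inequality and sum over dyadic blocks. ∎

**Lemma 10.** *For $X\ge H^2$, the system (15) has $O_\varepsilon(H^2X^{2+\varepsilon})$ solutions with all $|n_i|\le X$.*

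*Proof.* Fix the $h_i$, and put $s=h_1+h_2$, $d=n_1-n_2$, $d'=n_3-n_4$, $u=h_1d+sn_2$ and $u'=h_3d'+sn_4$. Since $s(h_1n_1^2+h_2n_2^2)=u^2+h_1h_2d^2$, the equation becomes

$$(u-u')(u+u')=\Phi(d,d'):=h_3h_4d'^2-h_1h_2d^2.$$

A pair $(d,d')$ with $\Phi(d,d')=0$ gives $O(X)$ solutions. Otherwise a solution is determined by $(d,d')$ and $\ell=u-u'$, where

$$0<|\ell|\ll HX,\qquad\ell\mid\Phi(d,d'),\qquad h_1d-h_3d'\equiv\ell\pmod s.\tag{16}$$

So each quadruple $(h_i)$ gives $O(X^{2+\varepsilon})$ solutions. This is enough for the $O(H^{2+\varepsilon})$ quadruples whose product is a square. For the others, $\Phi$ vanishes on $\mathbb Z^2$ only at the origin.

We claim that $\{\mathbf d\in\mathbb Z^2:\ell\mid\Phi(\mathbf d)\}$ is a union of at most $\tau(|\ell|)$ subgroups. It suffices to treat $\ell=p^k$. If $\Phi$ is irreducible over $\mathbb Q_p$, it is a multiple of a norm form, and the set is a subgroup by the ultrametric inequality. Otherwise $\Phi=cL_1L_2$, with $c\in\mathbb Z_p$ and primitive linear forms $L_1,L_2$ over $\mathbb Z_p$. Put $k'=\max(0,k-\operatorname{ord}_pc)$. The set is then the union of the subgroups $\{p^j\mid L_1,\ p^{k'-j}\mid L_2\}$ for $0\le j\le k'$. This proves the claim.

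Two distinct solutions of (16) with the same $\ell$ and in the same subgroup differ by a vector $\mathbf e\ne0$ with

$$|e_1|,|e_2|\le4X,\qquad h_1e_1\equiv h_3e_2\pmod s,\qquad\ell\mid\Phi(\mathbf e).$$

The first two conditions allow $O(X+X^2\gcd(h_1,h_2)/H)$ vectors. Each satisfies the third for $O(X^\varepsilon)$ values of $\ell$, because $\Phi(\mathbf e)\ne0$. Counting one further solution for each $\ell$ and each subgroup, we find

$$O\big(X^\varepsilon(HX+X^2\gcd(h_1,h_2)/H)\big)$$

solutions. The sum over the quadruples is $O(X^\varepsilon(H^4X+H^2X^2\log 2H))$, which is enough since $H^2\le X$. ∎

## Appendix: A selection lemma

Consider the closed dyadic subintervals of $[0,1]$. Those of length $2^{-n}$ have *level* $n$. Suppose that some of them are *forbidden*, each with an assigned *depth* between $1$ and its level. An interval is *alive* if it is contained in no forbidden interval. A point *survives* if it lies in an alive interval of every level.

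**Lemma 11.** *Let $1/2<\mu<1$. Suppose that, for all $n\ge r\ge1$, the forbidden intervals of level $n$ and depth $r$ fill at most a proportion $\varepsilon_r$ of each alive interval of level $n-r$. Suppose also that*

$$\sum_r\varepsilon_r\mu^{-r}\le\frac{1-\mu}2,$$

*and that no rational number survives. Then the surviving set has Hausdorff dimension at least $s=\log_2(2\mu)$.*

*Proof.* We first show that some point survives under the weaker condition $\sum_r\varepsilon_r\mu^{-r}\le1-\mu$. Let $m_n$ be the total length of the alive intervals of level $n$. Then $m_0=1$ and

$$m_n\ge m_{n-1}-\sum_{r\le n}\varepsilon_rm_{n-r}.$$

If $m_j\ge\mu m_{j-1}$ for all $j<n$, then $m_{n-r}\le\mu^{-r}m_{n-1}$, and so $m_n\ge\mu m_{n-1}$. By induction every $m_n$ is positive, and compactness gives a surviving point.

Now suppose that the surviving set has dimension less than $s$. Cover it by dyadic intervals $I_i$ with $\sum|I_i|^s\le(1-\mu)/2$. Forbid these as well, each with depth equal to its level $n_i$. This increases $\sum_r\varepsilon_r\mu^{-r}$ by at most $\sum(2\mu)^{-n_i}=\sum|I_i|^s$, so some point still survives. That point is irrational, so it lies in only one dyadic interval of each level. It therefore lies in no $I_i$, a contradiction. ∎
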